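\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand\Z{\mathbb Z}
\newcommand\Q{\mathbb Q}
\newcommand\PP{\mathbb P}
\newcommand\cO{\mathcal O}
\newcommand\cE{\mathcal E}
\newcommand\cF{\mathcal F}
\newcommand\cC{\mathcal C}
\newcommand\Gr{\operatorname{Gr}}
\newcommand\Proj{\operatorname{Proj}}
\newcommand\Sym{\operatorname{Sym}}

\title[Stable reduction and plurigenera]{Failure of stable reduction and of invariance of plurigenera in mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For each prime $p$ we construct, over a number field, a smooth projective variety with very ample canonical bundle which has semistable reduction at a place above $p$, but acquires stable reduction there over no field extension. So the theorem of Deligne and Mumford on curves does not extend to higher dimensions.

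We also construct a smooth projective family of minimal varieties of general type in mixed characteristic $(0,p)$ in which every plurigenus jumps. Both examples grow out of a torsion class in the cohomology of a line bundle on the flag variety for $GL_n$ over $\Z$.
\end{abstract}

\section{Introduction}

In what follows $R$ is a discrete valuation ring whose fraction field $K$ has characteristic $0$ and whose residue field $k$ has characteristic $p>0$. We require $k$ to be infinite, or finite with cardinality above a bound depending only on $p$. Thus $R$ may be the ring of Witt vectors of $\overline{\mathbb F}_p$ or a localization of a suitable number ring. We put $q=p$ if $p$ is odd, $q=8$ if $p=2$, and $d=q^2+2q-2$.

Our main result, Theorem 5.1, gives a smooth projective variety of dimension $d$ over $K$ with very ample canonical bundle which has a semistable model over $R$, but has no stable model over any discrete valuation ring dominating $R$. Stability is meant in the sense of Koll\'ar, Shepherd-Barron and Alexeev, and is recalled in Section 2. Our second result, Theorem 6.1, gives a smooth projective $R$-scheme $X$ of relative dimension $d$, with globally generated and big canonical bundle, such that
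\[
h^0(X_k,\omega^m)>h^0(X_K,\omega^m)\qquad\text{for all }m\geq1.
\]

The strategy is taken from the work of Andersen and Kaneda \cite{AK} on line bundles on flag varieties. They find cohomology which is absent in characteristic $0$ by means of exact sequences coming from a single simple root, and they use the universal coefficient theorem to move it between neighbouring degrees. We produce one such class for $GL_n$ and show that it survives in all symmetric powers of a certain bundle on a Grassmannian. The projectivization of this bundle is a Fano scheme over $\Z$. Our two varieties are a triple cover and a double cover of it. The dimension grows with $p$, and Section 7 discusses what this leaves open.

Stable reduction holds for curves over any discrete valuation ring \cite{DM}, and in all dimensions in equal characteristic $0$, see \cite{K2}. For surfaces in residue characteristic $p>5$ it has been reduced to locally stable reduction \cite{ABP}. Koll\'ar \cite{K3} showed that it fails for threefolds in \emph{equal} characteristic $p$, and Posva \cite{Po} found further families of that kind. The obstruction we use, a limit which is not $S_2$, is Koll\'ar's. Those families lie entirely in characteristic $p$, so they do not decide whether a variety of characteristic $0$ has stable reduction.

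Over the complex numbers plurigenera are constant in smooth families of general type \cite{Siu}. In mixed characteristic individual plurigenera can jump for elliptic surfaces \cite{KU}, and the first one can jump for surfaces with ample canonical bundle \cite{Suh}. Brivio \cite{Br} made all sufficiently divisible plurigenera jump for surface pairs of Kodaira dimension one, and \cite{K3} has such jumps for log canonical pairs of general type in equal characteristic. As far as we know, the case of smooth families of general type in mixed characteristic was open.

Lauritzen and Rao \cite{LR} and Totaro \cite{T1} already used flag varieties to obtain Fano varieties in characteristic $p$ with unexpected cohomology. Passing to a cone in order to get a canonical singularity which is not Cohen--Macaulay is an idea of Kov\'acs \cite{Kov}, developed in \cite{T1}. For such singularities in mixed characteristic, with $p\leq5$, see \cite{T2}.

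\section{Notation and preliminaries}

Let $t$ be a uniformizer of $R$. For an $R$-module or a sheaf $M$ we write $M[t]$ for the kernel of $t$. An \emph{extension} of $R$ is a discrete valuation ring $R'$ dominating $R$. All these rings are excellent, because their fraction fields have characteristic $0$. Canonical sheaves and divisors are taken relative to the base.

We call a projective $R$-scheme \emph{semistable} if it is locally smooth over $R$ or over $R[x,y]/(xy-t)$. Let $Y_K$ be a projective variety with canonical singularities and ample canonical class. A \emph{stable model} of $Y_K$ is a flat projective $R$-scheme $Z$ with generic fibre $Y_K$ such that
\begin{itemize}
\item[(a)] $Z$ is normal, $Z_k$ is reduced, $K_Z$ is $\Q$-Cartier and ample, and the pair $(Z,Z_k)$ is log canonical;
\item[(b)] $Z_k$ satisfies Serre's condition $S_2$.
\end{itemize}
Condition (a) is the usual definition of a stable family over a one-dimensional base \cite{K2}. Condition (b) is part of the definition of a stable variety, so it is needed for $Z_k$ to be a point of the moduli space. In equal characteristic $0$ it follows from (a).

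Next we introduce the Fano scheme. Put $n=q(q+1)/2+1$, so that $n\geq7$. Let $V=\Z^n$, with basis $e_1,\dots,e_n$ and dual basis $x_1,\dots,x_n$. Let $\Gr$ be the Grassmannian over $\Z$ of rank $2$ quotients of $V$, let $Q$ be the universal quotient, and set $U=Q^*$. We define
\[
\cE=D^qQ=(S^qU)^*,\qquad P=\PP(\cE)=\Proj\Sym\cE .
\]
The group $GL(V)$ acts on all these objects. The scheme $P$ is smooth over $\Z$ of relative dimension $q+2(n-2)=d$. Let $\xi=\cO_P(1)$, and let $H$ denote $\det Q$ as well as its pull-back to $P$.

The surjection $D^qV\otimes\cO\to\cE$ embeds $P$ in $\PP(D^qV)\times\Gr$. So $\xi$ is globally generated, and $\xi^a\otimes H$ is very ample for $a\geq1$. Since $\det\cE=H^{n-1}$ and $\omega_{\Gr}=H^{-n}$, we have
\begin{equation}\label{can}
\omega_P^{-1}=\xi^{q+1}\otimes H .
\end{equation}
For $m\geq0$ the projection to $\Gr$ gives
\begin{equation}\label{push}
H^i(P,\xi^m\otimes H^j)=H^i(\Gr,S^m\cE\otimes H^j).
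\end{equation}

Finally, let $L$ be a very ample line bundle on $P_R$. We write $\rho:T=\PP(\cO\oplus L)\to P_R$ and $\eta=\cO_T(1)$, so that
\begin{equation}\label{canT}
\omega_T=\eta^{-2}\otimes\rho^*(\omega_P\otimes L).
\end{equation}
The two summands give sections $z$ of $\eta$ and $w$ of $\eta\otimes\rho^*L^{-1}$. Let $E=\{w=0\}$, which is a copy of $P_R$. The sections $z$ and $wH^0(P_R,L)$ generate $\eta$ and define a morphism $g$ from $T$ onto the cone over $P_R$. It is an immersion outside $E$, and $E$ is the preimage of the vertex. The pair $(g,\rho)$ is a closed immersion.

Below, $\sigma_j$ denotes an element in the image of $S^jH^0(P_R,L)\to H^0(P_R,L^j)$. We call the $\sigma_j$ \emph{general} if their reductions lie in a suitable dense open set. Our assumption on $k$ ensures that general choices exist. The form of Bertini's theorem we need is that a general hyperplane section of a smooth locally closed subvariety of projective space is smooth \cite[Th\'eor\`eme 6.3]{Jo}.

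\section{Methods}

We use two tools. The first is the universal coefficient theorem, which plays the same role in \cite[Proposition 3.4]{AK}.

\begin{prop}\label{uct}
Let $X$ be flat and projective over $R$, and let $\cF$ be a vector bundle on $X$. Then
\[
h^0(X_k,\cF)-h^0(X_K,\cF)=\dim_kH^1(X,\cF)[t].
\]
\end{prop}

\begin{proof}
The $R$-module $H^0(X,\cF)$ is free, and multiplication by $t$ on $\cF$ gives the exact sequence
\[
0\to H^0(X,\cF)\otimes k\to H^0(X_k,\cF)\to H^1(X,\cF)[t]\to0.\qedhere
\]
\end{proof}

The second tool is a relative version of the first, combined with the standard argument for the uniqueness of stable limits.

\begin{prop}\label{model}
Let $X$ be semistable over $R$, with $X_K$ geometrically connected. Assume that $\omega_X$ is globally generated, and big on $X_K$. Put
\[
f:X\to Y=\Proj\bigoplus_{m\geq0}H^0(X,\omega_X^m),\qquad \cC=(R^1f_*\cO_X)[t].
\]
\begin{itemize}
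\item[i)] For every extension $R'$ of $R$, the scheme $Y\otimes R'$ is the unique model of its generic fibre satisfying {\rm(a)}.
\item[ii)] Suppose that $\cC\neq0$, that its support $\Sigma$ has codimension at least $2$ in $Y_k$, and that $f_*\cO_{X_k}$ has no non-zero local section supported in $\Sigma$. Then $Y_k$ is not $S_2$, and $Y_K$ has no stable model over any extension of $R$.
\end{itemize}
\end{prop}

\begin{proof}
i) The morphism $f$ is birational, $f_*\cO_X=\cO_Y$, and $\omega_X$ is the pull-back of an ample line bundle on $Y$. Hence $Y$ is normal, $K_Y$ is ample and $K_X=f^*K_Y$. Multiplication by $t$ on $\cO_X$ gives the exact sequence
\begin{equation}\label{rel}
0\to\cO_{Y_k}\to f_*\cO_{X_k}\to\cC\to0 ,
\end{equation}
so $Y_k$ is reduced. The pair $(X,X_k)$ is log canonical \cite[Corollary 2.11]{K1}, and $K_X+X_k=f^*(K_Y+Y_k)$. Thus $Y$ satisfies (a).

The same holds over $R'$. Indeed, the formation of $Y$ commutes with flat base change, and $X\otimes R'$ is normal with reduced special fibre. Over $R'$ the surface $xy=t$ has at worst a singularity of type $A$. Its minimal resolution is crepant and has a reduced normal crossings special fibre. So $X\otimes R'$ and its special fibre still form a log canonical pair. The uniqueness argument uses only these properties, and we therefore write $R$ for $R'$.

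Let $Z$ be a model of $Y_K$ satisfying (a). Let $\Gamma$ be the normalization of the closure in $X\times Z$ of the graph of $X_K\to Y_K$. Denote its projections by $\alpha$ and $\beta$, and put $\Delta=(\Gamma_k)_{\rm red}$. With compatible canonical divisors we write
\[
K_\Gamma+\Delta=\alpha^*(K_X+X_k)+\Delta_1=\beta^*(K_Z+Z_k)+\Delta_2 .
\]
Neither $\Delta_i$ has a horizontal component, because $\Gamma_K=X_K$ is crepant over $Y_K$. Both are effective, because both pairs are log canonical. Since $X_k$ and $Z_k$ are reduced, $\Delta_1$ is $\alpha$-exceptional and $\Delta_2$ is $\beta$-exceptional. Hence for sufficiently divisible $m$
\[
H^0(X,m(K_X+X_k))=H^0(\Gamma,m(K_\Gamma+\Delta))=H^0(Z,m(K_Z+Z_k)).
\]
The special fibres are principal divisors and $K_Z$ is ample. Taking $\Proj$ we get $Z\simeq Y$.

ii) If $Y_k$ were $S_2$, then $\cO_{Y_k}$ would have depth at least $2$ along $\Sigma$, so that $\mathcal Ext^1(\cC,\cO_{Y_k})=0$. Then \eqref{rel} would split locally, and $f_*\cO_{X_k}$ would have non-zero sections supported in $\Sigma$. So $Y_k$ is not $S_2$. The condition $S_2$ descends along field extensions, so the special fibre of $Y\otimes R'$ is not $S_2$ either. Now apply i).
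\end{proof}

\section{$H^1$ on $P$}

In this section we work over $\Z$. We write down a section modulo $q$, and then use a symmetry to show that it does not lift.

\subsection{A section modulo $q$}
As $U$ has rank $2$, we have the Koszul sequence of vector bundles
\[
0\to S^{q-2}U\otimes\Lambda^2U\to S^{q-1}U\otimes U\to S^qU\to0 ,
\]
whose first map sends $u\otimes(x\wedge y)$ to $ux\otimes y-uy\otimes x$. The derivative $S^qU\to S^{q-1}U\otimes U$ followed by the second map is multiplication by $q$. Modulo $q$ the derivative therefore defines a $GL(V)$-equivariant homomorphism
\[
\delta:S^qU/q\to(S^{q-2}U\otimes\Lambda^2U)/q .
\]
For a local basis $x,y$ of $U$ we have
\begin{equation}\label{delta}
\delta(x^q)=0,\qquad\delta(x^{q-1}y)=x^{q-2}\otimes(x\wedge y).
\end{equation}

We regard local sections of $S^rU$ as forms on $V$, and define three global sections:
\begin{itemize}
\item $s\in H^0(\cE)$ sends a form $u$ of degree $q$ to $u(e_1)$;
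\item $b\in H^0(H)$ is the Pl\"ucker coordinate $e_4\wedge e_5$;
\item $\varphi\in H^0(\cE/q)$ is $\delta$ followed by $u\otimes\theta\mapsto u(e_1)\langle e_2\wedge e_3,\theta\rangle$.
\end{itemize}
Fix $m\geq1$ and $j\in\{0,1\}$, and put
\[
\cF=S^m\cE\otimes H^j,\qquad\varphi_{m,j}=s^{m-1}\varphi\,b^j\in H^0(\Gr,\cF/q).
\]
For the diagonal torus this section has weight
\[
\mu=(mq-2)\epsilon_1+\epsilon_2+\epsilon_3+j(\epsilon_4+\epsilon_5).
\]

Take the $\Z$-point of $\Gr$ at which $U$ has basis $x=x_1+x_2+x_4$, $y=x_3+x_5$. By \eqref{delta}, both $s$ and $\varphi$ take the value $1$ on $x^q+x^{q-1}y$, and $b$ takes the value $1$ on $x\wedge y$. So $\varphi_{m,j}$ has additive order exactly $q$.

Let $\tau,\tau'\in GL(V)$ be the permutation matrices of $(2\,3)$ and $(4\,5)$, and set
\[
a=(1-\tau)(1-\tau')^j .
\]
This operator preserves $\mu$-weight spaces. The element $\tau$ fixes $s$ and $b$ and changes the sign of $\varphi$. The element $\tau'$ fixes $s$ and $\varphi$ and changes the sign of $b$. As $q$ does not divide $4$, we obtain
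\begin{equation}\label{sign}
a\,\varphi_{m,j}=2^{j+1}\varphi_{m,j}\neq0 .
\end{equation}

\subsection{The obstruction to lifting it}

\begin{prop}\label{tors}
Let $m\geq1$ and $j\in\{0,1\}$.
\begin{itemize}
\item[i)] The operator $a$ annihilates the $\mu$-weight space of $H^0(\Gr_\Q,\cF)$.
\item[ii)] The group $H^1(P,\xi^m\otimes H^j)$ has non-zero $p$-torsion.
\end{itemize}
\end{prop}

\begin{proof}
i) Over $\Q$ we have $\cE\simeq S^qQ$, and $S^m(S^qQ)$ is a direct sum of Schur functors $S_{(mq-i,i)}Q$. The value $i=1$ does not occur, because the weights $(mq,0)$ and $(mq-1,1)$ of the $GL_2$-module $S^m(S^q\Q^2)$ both have multiplicity one. By the Borel--Weil theorem, $H^0(\Gr_\Q,\cF)$ is therefore a direct sum of modules $S_\lambda V_\Q$ with
\begin{equation}\label{lam}
\lambda=(\lambda_1,\lambda_2),\qquad\lambda_1+\lambda_2=mq+2j,\qquad\lambda_2\neq j+1 .
\end{equation}

Let $V'$ be the $\Q$-span of $e_2,\dots,e_n$. By the branching rule, the part of $S_\lambda V_\Q$ of degree $mq-2$ in $e_1$ is, as a $GL(V')$-module, the sum of the $S_\nu V'$ with
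\[
\nu=(\nu_1,\nu_2),\qquad\nu_1+\nu_2=2j+2,\qquad\lambda_1\geq\nu_1\geq\lambda_2\geq\nu_2\geq0 .
\]
If $\nu_2=j+1$, then $\nu_1=j+1$ and so $\lambda_2=j+1$, contrary to \eqref{lam}. Hence $\nu_2\leq j$.

Now $S_\nu V'$ is a summand of $S^{\nu_1}V'\otimes S^{\nu_2}V'$. In the latter module the space of weight $\epsilon_2+\dots+\epsilon_{2j+3}$ has a monomial basis indexed by the subsets of $\{2,\dots,2j+3\}$ with $\nu_2$ elements. The operator $a$ involves $j+1$ disjoint transpositions, and a subset with at most $j$ elements is fixed by one of them. So $a$ kills every basis vector.

ii) By \eqref{push} the group in question is $H^1(\Gr,\cF)$. If it had no $p$-torsion, then $H^0(\Gr,\cF)\to H^0(\Gr,\cF/q)$ would be surjective. So $\varphi_{m,j}$ would have a lift $\psi$, which we may take of weight $\mu$. Since $H^0(\Gr,\cF)$ is torsion free, i) gives $a\psi=0$. This contradicts \eqref{sign}.
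\end{proof}

As $R$ is flat over $\Z$, it follows that
\begin{equation}\label{torsR}
H^1(P_R,\xi^m\otimes H^j)[t]\neq0\qquad(m\geq1,\ j=0,1).
\end{equation}

\begin{rem}
For $m=1$ this is a statement about line bundles on the full flag variety of $GL_n$. In the notation of \cite{AK}, let $\gamma$ be the first simple root and let $\lambda=q\omega_1+j\omega_2$. Pushing forward to $\Gr$ identifies $H^{i+1}(s_\gamma\cdot\lambda)$ with $H^i(\Gr,\cE\otimes H^j)$. So we have found an extra $H^2$ in a chamber where Bott's theorem gives only $H^1$. For odd $p$ the image of the transpose of $\delta$ is the kernel of $D^pQ\to S^pQ$ modulo $p$. This kernel is what the sequences of \cite{A} and \cite[Proposition 3.5]{AK} keep track of. The operator $a$ takes the place of the test by composition factors used there, and has the advantage of working for all $m$ at once.
\end{rem}

\section{The semistable case}

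We now write $P$ for $P_R$, and form $T$ with $L=\omega_P^{-1}$. This line bundle is very ample by \eqref{can}. By \eqref{torsR} with $m=q+1$ and $j=1$ we have
\begin{equation}\label{anti}
H^1(P,L)\neq0 .
\end{equation}
For general $\sigma_1,\sigma_2,\sigma_3$ let $X\subset T$ be the zero scheme of the section
\[
F=tz^3+wF',\qquad F'=\sigma_1z^2+\sigma_2zw+\sigma_3w^2,
\]
of $\eta^3$.

\begin{thm}\label{main}
The scheme $X$ is semistable over $R$. Its generic fibre is a smooth, projective, geometrically connected variety of dimension $d$ with very ample canonical bundle. This variety has no stable model over any extension of $R$.
\end{thm}

\begin{proof}
The special fibre is $X_k=E_k\cup S$, where $S=\{F'=0\}\subset T_k$. The sections $F'$ form a very ample linear system, because $(g,\rho)$ is a closed immersion. By Bertini's theorem $S$ is smooth and geometrically connected, and it meets $E_k$ transversally in the non-empty divisor $\{\sigma_1=0\}$.

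In particular $X$ is flat over $R$, and it is smooth at the points of $X_k$ outside $E_k\cap S$. Near a point of $E_k\cap S$ we trivialize $L$ and set $z=1$. Then $(w,-F')$ defines a smooth morphism from an open subset of $T$ to $\mathbb A^2_R$, and $X$ is the preimage of $xy=t$. Every point of $X$ specializes to a point of $X_k$. Hence $X$ is semistable and $X_K$ is smooth. It is geometrically connected because $X_k$ is.

By \eqref{canT} we have $\omega_T=\eta^{-2}$, so $\omega_X=\eta|_X$ is globally generated. On $E$ the equation of $X$ is $t=0$. Thus $X_K$ misses $E$ and is embedded by $g$, which shows that $\omega_{X_K}$ is very ample.

The morphism $f:X\to Y$ of Proposition \ref{model} is the first map in the Stein factorization of $g|_X$. It contracts $E_k$ to a point $y$ and is an isomorphism elsewhere. In particular $Y_K=X_K$, and $R^1f_*\cO_X$ is supported at $y$.

We claim that $R^1f_*\cO_X\neq0$. Let $T^\circ$, $X^\circ$ and $Y^\circ$ be the open sets where $z\neq0$. Then $Y^\circ$ is affine and $X^\circ=f^{-1}(Y^\circ)$, so we must show that $H^1(X^\circ,\cO)\neq0$. As $T^\circ$ is the total space of $L^{-1}$, we have
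\[
M:=H^1(T^\circ,\cO)=\bigoplus_{i\geq0}H^1(P,L^i),
\]
and this is non-zero by \eqref{anti}. In $T^\circ$ the scheme $X^\circ$ is cut out by the function $F=t+\sigma_1+\sigma_2+\sigma_3$, where $\sigma_i$ has degree $i$. So there is an injection
\[
M/FM\hookrightarrow H^1(X^\circ,\cO).
\]
Let $M_i$ be the lowest non-zero graded piece of $M$. The projection $M\to M_i/tM_i$ kills $FM$, and its target is non-zero by Nakayama's lemma. This proves the claim.

Thus $R^1f_*\cO_X$ is a non-zero module of finite length at the point $y\in Y_k$. Hence $\cC\neq0$, and its support $\{y\}$ has codimension $d\geq2$ in $Y_k$. Consider a local section of $f_*\cO_{X_k}$ supported at $y$. It is a function near $E_k$ which vanishes on $S\setminus E_k$, and hence on $S$. On $E_k$ it is constant, and the constant is $0$ because $E_k$ meets $S$. Since $X_k$ is reduced, the section is zero. Proposition \ref{model}.ii) now applies.
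\end{proof}

\section{The smooth case}

This time we form $T$ with $L=\xi^{q+2}\otimes H$. For general $\sigma_1,\sigma_2$ let $X\subset T$ be given by
\[
z^2+\sigma_1zw+\sigma_2w^2=0 .
\]

\begin{thm}\label{pluri}
The scheme $X$ is smooth and projective over $R$, with geometrically connected fibres of dimension $d$. The sheaf $\omega_X$ is globally generated, and big on both fibres. Moreover,
\begin{itemize}
\item[i)] $h^0(X_k,\omega^m)>h^0(X_K,\omega^m)$ for every $m\geq1$;
\item[ii)] the difference is at least $c\,m^{n-1}$ for some constant $c>0$;
\item[iii)] the canonical model of $X_K$ has no stable model over any extension of $R$.
\end{itemize}
\end{thm}

\begin{proof}
The scheme $X$ misses $E$, and $g$ identifies $X_k$ with a general quadric section of the cone. So $X_k$ is smooth by Bertini's theorem. The projection $\rho:X\to P$ is finite and flat, with $\rho_*\cO_X=\cO_P\oplus L^{-1}$. Hence $X$ is smooth over $R$, and its fibres are geometrically connected. By \eqref{can} and \eqref{canT},
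\[
\omega_X=\rho^*(\omega_P\otimes L)=\rho^*\xi .
\]

Let $\pi:P\to\PP(D^qV)_R$ be the morphism defined by $\xi$. A geometric point of $P_K$ is a plane $U\subset V^*$ together with a form $u\in S^qU$ up to scalar, and $\pi$ forgets the plane. Unless $u$ is a power of a linear form, its partial derivatives of order $q-1$ span $U$. So $\pi$ is generically injective on $P_K$, and $\xi$ has positive top self-intersection there. This number is the same on $P_k$. It follows that $\omega_X$ is big on both fibres.

i) Over either field $K$ or $k$ we have
\[
h^0(X,\omega^m)=h^0(P,\xi^m)+h^0(P,\xi^m\otimes L^{-1}).
\]
By Proposition \ref{uct} the second summand does not drop when we pass from $K$ to $k$. By Proposition \ref{uct} and \eqref{torsR} with $j=0$, the first one increases strictly.

ii) Let $\mathcal N$ be the cokernel of $\pi_*\cO_P\to\pi_*\cO_{P_k}$. It is a $GL_n$-equivariant coherent sheaf on $\PP(D^qV)_k$. By Serre vanishing, $h^0(\mathcal N(m))$ equals the jump of $h^0(P,\xi^m)$ for large $m$. So $\mathcal N\neq0$, and over $\bar k$ its support contains a closed orbit. That orbit is not a point, since no weight of $D^qV$ is a power of the determinant when $q<n$. A complete homogeneous space for $GL_n$ other than a point has dimension at least $n-1$. Hence the Hilbert polynomial of $\mathcal N$ has degree at least $n-1$. Together with i) this gives ii).

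iii) We use the notation of Proposition \ref{model}. For large $m$ we have
\[
H^1(X,\omega^m)=H^0(Y,R^1f_*\cO_X\otimes\omega_Y^m).
\]
This module has $t$-torsion by i) and Proposition \ref{uct}, so $\cC\neq0$. The support of $\cC$ lies in the locus over which $f$ has fibres of positive dimension. As $X_k$ is integral and $X_k\to Y_k$ is surjective and generically finite, this locus has codimension at least $2$ in $Y_k$, and $f_*\cO_{X_k}$ is torsion free. Proposition \ref{model}.ii) completes the proof.
\end{proof}

\section{Other dimensions}

Let $C$ be a smooth plane quartic over $R$. In either of the two constructions the canonical model of $X\times C$ is $Y\times C$, whose special fibre is again not $S_2$. Plurigenera are multiplicative in products. So examples with all the properties in Theorems \ref{main} and \ref{pluri} exist in every dimension at least $d$. For $p=3$ this means every dimension at least $13$.

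We do not know the least dimension in which either phenomenon occurs for a given $p$, and we do not claim that $d$ is optimal. The construction of Section 5 cannot work in dimensions up to $p$. It needs a smooth Fano scheme $P$ over $R$ with $H^1(P,\omega_P^{-i})\neq0$ for some $i\geq0$. When $R$ is unramified with perfect residue field and the fibres of $P$ have dimension at most $p$, this is excluded by \cite[Corollaire 2.8]{DI}. In particular our results leave open whether canonically polarized manifolds of a fixed dimension have stable reduction in all sufficiently large residue characteristics.

\end{document}
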